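\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Stable nonlocal minimal cones up to dimension five]{Stable nonlocal minimal cones of small order are flat up to dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable cones for the fractional perimeter of small order $s$. We prove that in $\R^4$ and $\R^5$ every such cone with smooth link is a half-space. No symmetry is assumed. Consequently, for small $s$, minimizers of the fractional perimeter are smooth up to dimension five, and their singular set in $\R^n$ has dimension at most $n-6$. In this regime flatness was known up to dimension three, and it fails in dimension seven. The proof combines positive definite kernels on the sphere with a nonlocal Stokes identity on the link.
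\end{abstract}

\maketitle

\section{Introduction}

We study cones $E\subset\R^n$ that solve the nonlocal minimal surface equation
\begin{equation}\label{eq:H}
\mathrm{P.V.}\int_{\R^n}\frac{\chi_E(y)-\chi_{E^c}(y)}{|x-y|^{n+s}}\,dy=0\qquad\text{for }x\in\partial E\setminus\{0\},
\end{equation}
where $s\in(0,1)$. This is the Euler--Lagrange equation of the fractional $s$-perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}. Blow-ups of minimizers are minimizing cones, so the size of the singular set is governed by the first dimension in which a nonflat cone appears.

For the classical perimeter, Simons \cite{Simons} proved that stable cones with smooth link are flat when $3\le n\le7$. The same holds for $s$ close to $1$: see \cite{CV} for minimizers and \cite{CCS1,CDSV,DSTV} for stable cones. For small $s$ the picture is different. D\'avila, del Pino and Wei \cite{DPW} found nonflat stable cones in $\R^7$, and Palatucci \cite{Pal} proved that one of them is minimizing. On the positive side, Savin and Valdinoci \cite{SV} classified minimizing cones in the plane. Stable cones in $\R^3$ were classified by Tsiamis \cite{Ts} for small $s$, and then by Thompson \cite{Th} for all $s$.

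Dimensions $4$, $5$ and $6$ for small $s$ are left open in \cite{Ts}. The Lawson cones are unstable in these dimensions \cite{DPW,GQWZ}, but the estimates of \cite{Th} for general cones give no conclusion when $n\ge4$. In this paper we settle dimensions $4$ and $5$.

\subsection{Setting of the problem and main result}
A \emph{regular cone} is an open cone $E\subset\R^n$ such that $\partial E\setminus\{0\}$ is a nonempty smooth embedded hypersurface with $E$ on one side. Let $\nu$ be its inner unit normal. We call $E$ a \emph{stable $s$-minimal cone} if \eqref{eq:H} holds and
\begin{equation}\label{eq:stab}
\iint_{\partial E\times\partial E}\frac{|\nu(x)-\nu(y)|^2\,\zeta(x)^2}{|x-y|^{n+s}}\le\iint_{\partial E\times\partial E}\frac{|\zeta(x)-\zeta(y)|^2}{|x-y|^{n+s}}
\end{equation}
for every $\zeta\in C_c^\infty(\partial E\setminus\{0\})$. Inequality \eqref{eq:stab} says that the second variation of the $s$-perimeter is nonnegative away from the vertex \cite{DPW,FFMMM}.

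\begin{thm}\label{thm:main}
There exists $s_0>0$ such that, for $0<s<s_0$ and $3\le n\le5$, every regular stable $s$-minimal cone in $\R^n$ is a half-space.
\end{thm}

We do not compute $s_0$, and the argument does not decide the case $n=6$.

\subsection{Consequences}
Known reductions turn Theorem \ref{thm:main} into the following statements.

\begin{cor}\label{cor:main}
Let $0<s<s_0$.
\begin{enumerate}
\item[(i)] The boundary of a minimizer of the $s$-perimeter in an open subset of $\R^n$ is smooth there if $n\le5$. If $n\ge6$, it is smooth outside a closed set of Hausdorff dimension at most $n-6$.
\item[(ii)] Every entire $s$-minimal graph over $\R^n$, $n\le5$, is affine.
\item[(iii)] For $3\le n\le5$, every stable solution $v:\R^n\to(-1,1)$ of $(-\Delta)^{s/2}v=v-v^3$ is one-dimensional. In particular, this applies to solutions with $\partial_{x_n}v>0$.
\end{enumerate}
\end{cor}

In view of \cite{Pal}, for small $s$ the first dimension with a singular minimizer is $6$ or $7$.

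\subsection{Strategies and prior work}
Our starting point is due to Tsiamis \cite{Ts}. He reduced \eqref{eq:stab} to an inequality on the link, tested it with the functions $1-a\cdot\nu$, and showed that stable links have bounded area and nearly bisect the sphere as $s\to0$. He also proved pinching theorems near the half-space. From Thompson \cite[Proposition 4.1]{Th} we take the idea of bounding the integral of a kernel over the link by its value on an equator, plus a multiple of the oscillation of $\nu$. We prove the forms of these facts that we need.

We then treat the link as a measure on $S^4$ and split each kernel into a cubic polynomial and a nonnegative remainder. The polynomial part is handled by positive definiteness, as in the linear programming bounds for spherical codes and energies \cite{DGS,Y1,CK}. The area of the link is bounded from below with a kernel modelled on Yudin's bound for spherical designs \cite{Y2}. The underlying comparison between area and correlations is in the spirit of \cite{Led} and of the Crofton estimate in \cite{Th}.

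Two further estimates make dimension five accessible. The first is an explicit bound on the mean normal of a nonflat stable link. It comes from testing with the negative part of a component of $\nu$, a device related to the translation arguments of \cite{SV,CSV}. The second recovers part of the energy carried by the remainder of the kernel. It rests on an exact identity that ties the oscillation of $\nu$ at short distances to the matrix $\int x\otimes\nu$.

\subsection{Organization of the paper}
Section \ref{sec:link} transfers stability to the link. Section \ref{sec:heur} describes the argument informally. Section \ref{sec:prelim} collects formulas for spherical means. Section \ref{sec:est} contains the main estimates, and Section \ref{sec:lower} combines them into one inequality among finitely many quantities. Section \ref{sec:proof} proves Theorem \ref{thm:main} and Corollary \ref{cor:main}. Two lemmas of Section \ref{sec:est} are proved in Sections \ref{sec:b} and \ref{sec:short}.

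\subsection{Notations}
The sphere $S^4$ carries its uniform probability measure $dx$. For $x,y\in S^4$ we write
\[
c=x\cdot y=\cos\theta,\qquad z=1-c=\tfrac12|x-y|^2,\qquad \xi=\tfrac12(1+c).
\]
Kernels are functions of $c$, and a dot denotes $d/dc$. A prime denotes evaluation at $y$, so that $\nu=\nu(x)$ and $\nu'=\nu(y)$. We set $\nu_e=\nu\cdot e$ and $t^\pm=\max\{\pm t,0\}$. For matrices, $B:S$ is the Hilbert--Schmidt product and $|B|^2=B:B$.

Outside Section \ref{sec:link}, $C$ is an absolute constant, and $o(1)$ tends to zero as $s\to0$, uniformly over all cones considered. Decimal constants in inequalities are rounded in the safe direction.

\section{Stability on the link}\label{sec:link}

Let $E\subset\R^n$ be a regular stable $s$-minimal cone, $3\le n\le5$. We work with $E\times\R^{5-n}\subset\R^5$. It satisfies \eqref{eq:H} and \eqref{eq:stab} away from $\{0\}\times\R^{5-n}$. To see this, integrate the kernel in the added variables $t$, apply \eqref{eq:stab} to $(\int\zeta^2\,dt)^{1/2}$, and use the triangle inequality in $L^2(dt)$.

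Let $u:S^4\to\{\pm1\}$ equal $1$ exactly on this cone. Set $Z=S^4\cap(\{0\}\times\R^{5-n})$, which is empty if $n=5$, and let $\Gamma$ be the boundary of $\{u=1\}$ in $S^4\setminus Z$. Define
\[
\mu=\frac{2}{\mathcal H^4(S^4)}\,\mathcal H^3|_\Gamma,\qquad\text{so that}\qquad \nabla u=\nu\mu .
\]
Integrals written without a measure are taken with respect to $\mu$ or $\mu\otimes\mu$.

For $0\le s<1$, put $\beta=(3-s)/2$ and
\[
K_s=\int_\R\frac{\cosh(\beta t)\,dt}{(2\cosh t-2c)^{\frac{5+s}2}},\qquad
K_s^*=\int_\R\frac{dt}{(2\cosh t-2c)^{\frac{5+s}2}},\qquad T_s=K_s-K_s^*\ge0 .
\]
Note that $K_s=\int_0^\infty\rho^3|x-\rho y|^{-5-s}d\rho$. Let $V(x)=\int K_s(1-\nu\cdot\nu')\,d\mu(y)$. Applying the divergence theorem to \eqref{eq:H}, and differentiating \eqref{eq:H} along translations, gives the standard identities (see \cite[Section 2]{Ts})
\begin{equation}\label{eq:jacobi}
\int K_s\,x\cdot\nu'\,d\mu(y)=0,\qquad \mathrm{P.V.}\int K_s(\nu-\nu')\,d\mu(y)=V\nu\qquad\text{for }x\in\Gamma.
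\end{equation}

\begin{lem}\label{lem:tests}
Let $e\in S^4$, $\lambda\in\R$ and $\varphi=1-\lambda\nu_e$. Then
\begin{align}
\iint K_s(1-\nu\cdot\nu')&\le\iint T_s\,\varphi\varphi',\label{eq:test1}\\
\iint K_s\,\nu_e^-(\nu_e')^+&\le\iint T_s\,\nu_e^-(\nu_e')^-.\label{eq:test2}
\end{align}
\end{lem}

\begin{proof}
Let $g$ be Lipschitz with compact support in $\Gamma$. Use \eqref{eq:stab} with $\zeta(e^tx)=e^{-\beta t}\chi(t/R)g(x)$, where $\chi\in C_c^\infty(\R)$ and $\int\chi^2dt=1$. Dividing by $R$ and letting $R\to\infty$ gives the inequality of \cite[Proposition 2.10]{Ts},
\begin{equation}\label{eq:angular}
\int Vg^2\le\frac12\iint K_s|g-g'|^2+\iint T_s\,gg'.
\end{equation}
By \eqref{eq:jacobi} we also have
\begin{equation}\label{eq:weak}
\frac12\iint K_s(g-g')(\nu_e-\nu_e')=\int Vg\nu_e.
\end{equation}

Both formulas extend to every Lipschitz function $g$ of $\nu$. Indeed, if $n<5$ and $d=\operatorname{dist}(\cdot,Z)$, then
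\[
|g-g'|\le C|x-y|/d(x),\qquad \mu(B_r(x))\le Cr^3,\qquad \mu(\{d<r\})\le Cr^{n-1},
\]
with $C$ depending on the cone. Hence $V\le Cd^{-1-s}$ is integrable. Cutting off $g$ at distance $r$ from $Z$ changes it by a function whose squared $K_s$-seminorm is $O(r^{n-2-s})$. Finally, $T_s\le C\theta^{-2-s}$ is integrable on $\Gamma\times\Gamma$.

Taking $g=1$ and $g=\nu_e$ in \eqref{eq:weak} gives $\int V\nu_e=0$ and $\frac12\iint K_s|\nu_e-\nu_e'|^2=\int V\nu_e^2$. So \eqref{eq:angular} with $g=\varphi$ is \eqref{eq:test1}. For $g=\nu_e^-$, identity \eqref{eq:weak} reads
\[
\int Vg^2-\frac12\iint K_s|g-g'|^2=\iint K_s\,\nu_e^-(\nu_e')^+,
\]
and \eqref{eq:test2} follows from \eqref{eq:angular}.
\end{proof}

At $s=0$ the kernels are almost elementary.

\begin{lem}\label{lem:kernels}
We have $K_0=\frac1{3z^2}+\frac1{3z}$ and $T_0=\frac3{8z}-r$, where $r\ge0$ and $r-0.0195$ is a positive semidefinite kernel. In particular, $K_0^*\ge\frac1{4z^2}$.
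\end{lem}

\begin{proof}
The substitution $v=2\sinh(t/2)$ gives
\[
K_0=\int_\R\frac{(1+v^2)\,dv}{(v^2+2z)^{5/2}},\qquad K_0^*=\int_\R\frac{(1+v^2/4)^{-1/2}\,dv}{(v^2+2z)^{5/2}}.
\]
The two formulas follow, with
\[
r=\int_\R\frac{(1+v^2/4)^{-1/2}-1+v^2/8}{(v^2+2-2c)^{5/2}}\,dv.
\]
The numerator is nonnegative, so $r$ is a power series in $c$ with nonnegative coefficients. It is therefore positive semidefinite, and remains so after its mean is subtracted. Since $\int|x-\rho y|^{-5}dy=(1-\rho^2)^{-1}$ for $\rho<1$,
\[
\int T_0\,dy=\int_0^1\frac{(1-\rho^{3/2})^2}{1-\rho^2}\,d\rho=\frac72-\frac\pi2-2\log2<0.543.
\]
As $\int\frac3{8z}\,dy=\frac9{16}$, the mean of $r$ exceeds $0.0195$.
\end{proof}

\section{Heuristics}\label{sec:heur}

This section is informal and is not used in the proofs. Set $s=0$, and suppose that $u$ has no spherical harmonics of degree $0$ or $1$. We want to contradict \eqref{eq:test1} with $\lambda=0$.

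Both sides of \eqref{eq:test1} are quadratic forms in the measures $\mu$ and $\nu\mu$. After the kernels are replaced by suitable polynomials, the terms in $\mu$ give a positive multiple of the squared area. The terms in $\nu\mu=\nabla u$ only involve the low harmonics of $u$, and the most harmful one has degree two. This harmonic is encoded by the matrix $B=\int x\otimes\nu$.

The replacement discards the oscillation of $\nu$ at short distances, so it is efficient only if $\Gamma$ is nearly totally geodesic. However, for a constant matrix $S$, the tangential divergence theorem applied to the field $S\nu$ writes $B:S$ as an integral that is linear in the second fundamental form. Thus a large $B$ forces $\Gamma$ to bend, and the discarded energy is large exactly when it is needed. Lemma \ref{lem:short} is a nonlocal version of this observation.

A first harmonic of $u$ weakens the bound on the area. We compensate for it by taking $\lambda>0$. This works as long as $|\int\nu|$ stays well below its value $3/2$ for a half-space, which is guaranteed by Lemma \ref{lem:b}.

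\section{Preliminary results on spherical means}\label{sec:prelim}

Fix $x\in S^4$ and write $y=x\cos\theta+\omega\sin\theta$, with $\omega$ in the unit sphere $S^3$ of $x^\perp$. Then $dy=\frac34\sin^3\theta\,d\theta\,d\omega$, where $d\omega$ has mass one. Define
\[
M_\theta(x)=\int u(y)\,d\omega,\qquad\Phi_\theta(x)=\frac{3\pi}4\int u(y)\,\omega\,d\omega.
\]
If $\Gamma$ is an equator and $x\in\Gamma$, then $M_\theta=0$ and $\Phi_\theta=\nu$.

\begin{lem}\label{lem:means}
We have $|\Phi_\theta|^2+M_\theta^2\le1$. In particular, $\delta_\theta:=1-\nu\cdot\Phi_\theta\in[0,2]$ on $\Gamma$.
\end{lem}

\begin{proof}
Let $u_{\rm ev}$ and $u_{\rm odd}$ be the even and odd parts of $u$ in $\omega$, so that $|u_{\rm ev}|+|u_{\rm odd}|=1$. Choose $a\in[0,1]$ with $\int|u_{\rm ev}|\,d\omega=\frac4\pi\int_0^a\sqrt{1-t^2}\,dt$, which is the measure of $\{|\omega_1|<a\}$. Then
\[
|\Phi_\theta|\le\frac{3\pi}4\int_{\{|\omega_1|>a\}}|\omega_1|\,d\omega=(1-a^2)^{3/2}=:q,\qquad |M_\theta|\le\min\Big\{\frac{4a}\pi,\,1-\frac{4q}{3\pi}\Big\}.
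\]
If $a^2\le\frac13$, use $q^2\le1-2a^2$ and the first bound on $M_\theta$. Otherwise $q<0.55$, and the second bound suffices.
\end{proof}

For a kernel $G$ of class $W^{1,1}(S^4)$ in $y$, set $\Psi[G](x)=\int G\,\nu'\,d\mu(y)$. By the divergence theorem,
\begin{equation}\label{eq:Psi}
\Psi[G]=\int u(y)\big(4Gy-\dot G\,(x-cy)\big)dy=\int_0^\pi\big(\alpha_G\,\Phi_\theta+\beta_G\,M_\theta\,x\big)\,d\theta,
\end{equation}
where
\[
\alpha_G=\frac1\pi(4G+c\dot G)\sin^4\theta,\qquad\beta_G=\frac34\frac{d}{d\theta}(G\sin^4\theta).
\]
In particular $|\Psi[G]|\le C\|G\|_{W^{1,1}}$. Since $\nu\cdot x=0$, we also have
\begin{equation}\label{eq:flat}
\nu\cdot\Psi[G]\le\int_0^\pi|\alpha_G|\,d\theta=\frac3\pi\int_0^\pi G\sin^2\theta\,d\theta+2\int_0^\pi\alpha_G^-\,d\theta .
\end{equation}

We now name the quantities that enter the proof. Let $\bar u=\int u\,dx$ and
\[
p=\mu(\Gamma),\qquad be=\int\nu=4\int ux\,dx,\qquad B=\int x\otimes\nu=\int u\,(5x\otimes x-\mathrm{Id})\,dx,
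\]
where $b\in[0,\frac32]$ and $e\in S^4$. The matrix $B$ is symmetric and traceless. Let $N$ be the sum of its positive eigenvalues, and set
\[
Y=|B|^2,\qquad m=|Be|,\qquad J=\int(1-\nu_e^2).
\]
We fix a symmetric orthogonal matrix $S$ with $B:S=2N$.

A subscript $\ell$ on a function or measure denotes its component of degree $\ell$ in spherical harmonics. Put $X_\ell=\|u_\ell\|_{L^2}^2$. Then
\[
\sum_\ell X_\ell=1,\qquad X_0=\bar u^2,\qquad X_1=\tfrac5{16}b^2,\qquad X_2=\tfrac7{10}Y.
\]
Let $P_\ell$ be the zonal polynomials of $S^4$ with $P_\ell(1)=1$. For a polynomial kernel $G$, the Funk--Hecke formula reads
\begin{equation}\label{eq:FH}
\iint G\,gg'=\sum_\ell\hat G_\ell\,\|(g\mu)_\ell\|^2,\qquad\hat G_\ell=\frac34\int_{-1}^1GP_\ell\,(1-c^2)\,dc.
\end{equation}
The components of $\nabla u_\ell$ have degrees $\ell-1$ and $\ell+1$, with squared norms $\frac{\ell(\ell+3)^2}{2\ell+3}X_\ell$ and $\frac{\ell^2(\ell+3)}{2\ell+3}X_\ell$. Different $\ell$ give orthogonal contributions, by rotation invariance. Hence the numbers $w_\ell=\|(\nu\mu)_\ell\|^2$ satisfy
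\begin{equation}\label{eq:w}
w_0=b^2,\qquad w_1=5Y,\qquad w_2=\tfrac14b^2+12X_3,\qquad w_3=2Y+\tfrac{196}{11}X_4.
\end{equation}
Moreover, $\|(\nu_e\mu)_1\|^2=5m^2$.

\section{The limit inequality, the moments, and the area}\label{sec:est}

\subsection{The limit inequality}
We first replace $s$ by $0$ in the kernels, with uniform errors.

\begin{lem}\label{lem:limit}
For small $s$ we have $p\le C$ and $\bar u=o(1)$. Moreover, for $0\le\lambda\le1$ and $\varphi=1-\lambda\nu_e$,
\begin{equation}\label{eq:limit}
\iint K_0(1-\nu\cdot\nu')\le\iint\Big(\frac3{8z}-0.0195\Big)\varphi\varphi'+o(1).
\end{equation}
\end{lem}

\begin{proof}
Let $s\le\frac18$. The definitions give $T_s\le C\theta^{-2-s}$ and $|\partial_\theta T_s|\le C\theta^{-3-s}$. By dominated convergence $T_s\to T_0$ in $W^{1,1}(S^4)$, so
\begin{equation}\label{eq:Tconv}
\sup|\Psi[T_s]-\Psi[T_0]|=o(1).
\end{equation}
The mean of $2\cosh t-2c$ for the weight $(2\cosh t-2c)^{-5/2}dt$ is bounded uniformly in $c$. Jensen's inequality then gives constants $\vartheta_s\le1$ with
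\begin{equation}\label{eq:Kconv}
K_s^*\ge\vartheta_sK_0^*,\qquad\vartheta_s\to1 .
\end{equation}
Subtracting $\iint T_s(1-\nu\cdot\nu')$ from \eqref{eq:test1}, we obtain
\begin{equation}\label{eq:test1bis}
\vartheta_s\iint K_0^*(1-\nu\cdot\nu')\le\int(\nu-2\lambda e+\lambda^2\nu_ee)\cdot\Psi[T_s].
\end{equation}
Hence $\frac14(p^2-b^2)\le\iint z^{-2}(1-\nu\cdot\nu')\le Cp$, and so $p\le C$. We may now replace $\vartheta_s$ by $1$ and $T_s$ by $T_0$ in \eqref{eq:test1bis}, with error $o(1)$. Adding $\iint T_0(1-\nu\cdot\nu')$ and using Lemma \ref{lem:kernels} gives \eqref{eq:limit}.

It remains to estimate $\bar u$. Since $K_0\sin^4\theta=\frac13(2+3c-c^3)$, we have $\beta_{K_0}=-\frac34\sin^3\theta$. Apply \eqref{eq:Psi} to $\min\{K_0,R\}$ and let $R\to\infty$. As $M_\theta(x)\to0$ when $\theta\to0$ for $x\in\Gamma$, this gives $\int K_0\,x\cdot\nu'\,d\mu(y)=-\bar u$. By \eqref{eq:jacobi} and symmetrization,
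\[
p\,\bar u=\frac12\iint(K_0-K_s)\,(\nu-\nu')\cdot(x-y).
\]
Differentiating in $s$ shows that $|K_s-K_0|\le Cs\,\theta^{-17/4}$. Also,
\[
\iint z^{-5/4}=\int\nu\cdot\Psi[z^{-5/4}]+\iint z^{-5/4}(1-\nu\cdot\nu')\le Cp.
\]
By the Cauchy--Schwarz inequality,
\[
p|\bar u|\le Cs\Big(\iint z^{-2}|\nu-\nu'|^2\Big)^{1/2}\Big(\iint z^{-5/4}\Big)^{1/2}\le Csp.\qedhere
\]
\end{proof}

\subsection{The moments}
The next lemma is the only place where we use that the cone is not flat. Its proof is in Section \ref{sec:b}.

\begin{lem}\label{lem:b}
If $s$ is small and $E$ is not a half-space, then $b\le1.07$.
\end{lem}

The bound $|u|\le1$ restricts the matrix $B$ as follows.

\begin{lem}\label{lem:B}
For small $s$,
\begin{gather}
Y\le\min\Big\{2N^2,\ \frac4\pi N,\ \frac23N+\frac4{3\pi}\Big\},\label{eq:Y}\\
m\le\min\{N,\ 0.86,\ 1.241-0.75\,b\},\label{eq:m}\\
J\ge0.8\,(2N-m)-0.16\,p.\label{eq:J}
\end{gather}
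\end{lem}

\begin{proof}
The bounds $Y\le2N^2$ and $m\le N$ hold for every traceless symmetric matrix.

Let $S_{ij}$ be any symmetric matrix with eigenvalue $1/i$ of multiplicity $i$, eigenvalue $-1/j$ of multiplicity $j$, and all other eigenvalues zero. Then
\[
B:S_{ij}\le5\int|x\cdot S_{ij}x|\,dx=(i+j)\,\mathbb E\Big|\frac ti-\frac{1-t}j\Big|=:n_{ij},
\]
where $t$ has the Beta$(\frac i2,\frac j2)$ law. We have $n_{ij}=n_{ji}$ and
\[
n_{11}=\frac4\pi,\quad n_{12}=\frac2{\sqrt3},\quad n_{13}=\frac{2\sqrt3}\pi,\quad n_{14}=\frac{12}{5\sqrt5},\quad n_{22}=1,\quad n_{23}=2\Big(\frac35\Big)^{3/2}.
\]
In each case $n_{ij}\le\min\{\frac4\pi,\frac13(2+\frac1i+\frac1j)\}$. The case $(1,4)$ shows that all eigenvalues of $B$ have modulus at most $\frac45n_{14}<0.86$. The case $(1,1)$ shows that the difference $\Delta$ between the extreme eigenvalues is at most $\frac4\pi$.

Assume $B\ne0$. The positive part of $B/N$ is a convex combination of orthogonal projections divided by their ranks, taken along a flag of eigenvectors. The same holds for the negative part. Multiplying the two sets of weights gives $B=\sum a_{ij}S_{ij}$, with
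\[
a_{ij}\ge0,\qquad\sum a_{ij}=N,\qquad\sum a_{ij}\Big(\frac1i+\frac1j\Big)=\Delta.
\]
Thus $Y\le\sum a_{ij}n_{ij}$, and \eqref{eq:Y} follows.

Let $a=\frac35$ and $\tilde e\in S^4$. By the symmetry $x\mapsto-x$ and the Hardy--Littlewood rearrangement inequality,
\begin{align*}
\frac{ab}4+\frac{\tilde e\cdot Be-|\bar u|}5&\le\int|x\cdot e|\,|a+x\cdot\tilde e|\,dx=\int|x\cdot e|\max\{a,|x\cdot\tilde e|\}\,dx\\
&\le\int|x\cdot e|\max\{a,|x\cdot e|\}\,dx=\frac15+\frac{a^3}4-\frac{3a^5}{40}.
\end{align*}
So $m\le1.24084-0.75\,b+|\bar u|$, which completes \eqref{eq:m}. Finally,
\[
2N=Se\cdot Be+\int Sx\cdot(\nu-\nu_ee)\le m+\sqrt{pJ},
\]
and $0.8\sqrt{pJ}\le J+0.16\,p$.
\end{proof}

\subsection{The area}
Let $F=57\,\xi^{16}$ and $Q=\xi^{18}(1+9z)$. Then $\partial_\theta Q=-\frac34F\sin^3\theta$, and
\[
\hat F_\ell=\prod_{j=1}^\ell\frac{17-j}{19+j}\ge0,\qquad(\hat F_0,\dots,\hat F_4)=\Big(1,\frac45,\frac47,\frac4{11},\frac{52}{253}\Big).
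\]
We measure the deviation of $\Gamma$ from its tangent equators by
\[
\mathcal D=\frac4{3\pi}\int_0^\pi Q\int\delta_\theta\,d\mu\,d\theta\ge0.
\]

\begin{lem}\label{lem:area}
For all $A_1,A_2\ge0$,
\[
(2.1734A_1+0.2595A_2)\,p\ge A_2+A_2\mathcal D+\sum_{\ell\ge0}\big(\ell(\ell+3)A_1-A_2\big)\hat F_\ell X_\ell .
\]
\end{lem}

\begin{proof}
We have $\int uM_\theta\,dx=\sum X_\ell P_\ell(\cos\theta)$. Differentiate in $\theta$, using $\nabla u=\nu\mu$ and the invariance of $dx\,d\omega$ under the geodesic flow. In the sense of distributions,
\[
-\frac d{d\theta}\sum X_\ell P_\ell(\cos\theta)=\frac4{3\pi}\int\nu\cdot\Phi_\theta=\frac4{3\pi}\Big(p-\int\delta_\theta\Big).
\]
Integrating against $Q$, and against $\frac34\dot F\sin^4\theta\ge0$, gives
\[
1-\sum\hat F_\ell X_\ell=\frac{4p}{3\pi}\int_0^\pi Q\,d\theta-\mathcal D,\qquad\sum\ell(\ell+3)\hat F_\ell X_\ell\le\frac p\pi\int_0^\pi\dot F\sin^4\theta\,d\theta.
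\]
With $a=\frac1\pi\int_0^\pi\xi^{18}d\theta=\binom{36}{18}4^{-18}=0.1320606\ldots$, the coefficients of $p$ are $\frac{112}{57}a<0.2595$ and $\frac{576}{35}a<2.1734$.
\end{proof}

\subsection{The energy at short distances}
Set
\[
\Pi=\tfrac15\,c\,(3c+2).
\]
The following lemma is proved in Section \ref{sec:short}. It uses neither the equation nor stability.

\begin{lem}\label{lem:short}
We have
\[
\iint\Pi^2\Big(\frac1{3z^2}+\frac{25}{192\,z}\Big)(1-\nu\cdot\nu')\ge0.821\,N-0.231\,p-\frac32\mathcal D.
\]
\end{lem}

\section{Construction of the lower bound}\label{sec:lower}

We call a triple $(\lambda,A_1,A_2)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
0\le\lambda\le0.84,\qquad\tfrac32\le A_2\le4,\qquad18A_1-A_2\ge2+0.85\lambda^2.
\end{equation}
For such a triple, define
\begin{align*}
\mathcal P&=0.676+2.1734A_1+0.2595A_2+0.5162\lambda^2-0.837\lambda b,\\
\mathcal Q&=A_2+0.89\lambda b-\big(0.893+\tfrac14A_2-A_1+0.425\lambda^2\big)b^2-\lambda^2(0.673m^2+0.356m)\\
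&\quad+(0.821+0.712\lambda^2)N-(1.241-4A_1+0.4A_2)Y.
\end{align*}

\begin{prop}\label{prop:lower}
Uniformly over admissible triples, $\mathcal Q-\mathcal P^2/1.836\le o(1)$.
\end{prop}

\begin{proof}
Hermite interpolation at the zeros of $\Pi$ gives the exact identities
\[
K_0=k+\Pi^2\Big(\frac1{3z^2}+\frac7{5z}\Big),\qquad\frac3{8z}-0.0195=\tau+U,\qquad U=\frac{3\,\Pi^2}{8z},
\]
where
\[
k=\tfrac23+c+1.056c^2+0.504c^3,\qquad\tau=0.3555+0.375c+0.315c^2+0.135c^3.
\]

\medskip\noindent\textbf{Step 1: the remainders.} We compute $\frac3\pi\int_0^\pi U\sin^2\theta\,d\theta=0.444375$ and
\[
\alpha_U=\frac3{8\pi}\,c^2(1+c)^2(0.6c+0.4)(2.4+2.8c-4.2c^2).
\]
This can be negative only for $-\frac23<c<-0.49$. That range has length less than $0.22$ in $\theta$, and there $|\alpha_U|\le\frac3{8\pi}\cdot\frac1{16}\cdot0.106\cdot\frac43<0.0011$. By \eqref{eq:flat}, $\nu\cdot\Psi[U]\le0.445$. Since $U\ge0$,
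\[
\iint U\varphi\varphi'\le\iint U\varphi^2\le0.445\int\varphi^2+(1+\lambda)^2\iint U(1-\nu\cdot\nu').
\]
For $\lambda\le0.84$ we have $\frac75-\frac38(1+\lambda)^2\ge0.1304>\frac{25}{192}$. So \eqref{eq:limit} and Lemma \ref{lem:short} give
\begin{equation}\label{eq:step1}
\iint\big(k(1-\nu\cdot\nu')-\tau\varphi\varphi'\big)-0.445\int\varphi^2+0.821N-0.231p-\frac32\mathcal D\le o(1).
\end{equation}
Moreover $\int\varphi^2=p-2\lambda b+\lambda^2(p-J)$, so \eqref{eq:J} yields
\begin{equation}\label{eq:phi2}
0.445\int\varphi^2\le0.445p-0.89\lambda b+\lambda^2(0.5162p-0.712N+0.356m).
\end{equation}

\medskip\noindent\textbf{Step 2: the polynomials.} For $G=\sum_{j\le3}a_jc^j$, the coefficients $\hat G_0,\dots,\hat G_3$ are $a_0+\frac15a_2$, $\frac15a_1+\frac3{35}a_3$, $\frac2{35}a_2$ and $\frac2{105}a_3$. To six decimals,
\[
\begin{array}{c|cccc}
\ell&0&1&2&3\\\hline
\hat k_\ell&0.877867&0.2432&0.060343&0.0096\\
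\hat\tau_\ell&0.4185&0.086571&0.018&0.002571
\end{array}
\]
By \eqref{eq:FH}, the double integral in \eqref{eq:step1} equals
\[
\sum_{\ell=0}^3\Big(\hat k_\ell\|\mu_\ell\|^2-\hat\tau_\ell\|\mu_\ell-\lambda(\nu_e\mu)_\ell\|^2-\hat k_\ell w_\ell\Big).
\]
For $\ell=0$ we have $\mu_0=p$ and $(\nu_e\mu)_0=b$. For $\ell=1,2,3$ we minimize over $\mu_\ell$. The first two terms together are then at least
\[
-\lambda^2\frac{\hat k_\ell\hat\tau_\ell}{\hat k_\ell-\hat\tau_\ell}\|(\nu_e\mu)_\ell\|^2,
\]
and the three fractions are smaller than $0.1345$, $0.02566$ and $0.0036$. We use $\|(\nu_e\mu)_1\|^2=5m^2$, the bound $\|(\nu_e\mu)_\ell\|^2\le w_\ell$ for $\ell=2,3$, and \eqref{eq:w}. It follows that the double integral is at least
\begin{equation}\label{eq:step2}
\begin{split}
&0.459p^2+0.837\lambda bp-(0.893+0.425\lambda^2)b^2-0.673\lambda^2m^2\\
&\qquad-1.241Y-(0.725+0.308\lambda^2)X_3-0.23X_4 .
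\end{split}
\end{equation}

\medskip\noindent\textbf{Step 3: the area.} Since $A_2\ge\frac32$ and $X_0=o(1)$, Lemma \ref{lem:area} gives
\begin{equation}\label{eq:step3}
\begin{split}
-\tfrac32\mathcal D\ge{}&A_2-(2.1734A_1+0.2595A_2)p+(A_1-\tfrac14A_2)b^2+(4A_1-0.4A_2)Y\\
&+\tfrac4{11}(18A_1-A_2)X_3+\tfrac{52}{253}(28A_1-A_2)X_4-o(1).
\end{split}
\end{equation}
Here we dropped the terms with $\ell\ge5$, which are nonnegative. By \eqref{eq:adm}, the terms in $X_3$ and $X_4$ dominate those in \eqref{eq:step2}. Inserting \eqref{eq:phi2}--\eqref{eq:step3} into \eqref{eq:step1}, we find
\[
0.459p^2-\mathcal Pp+\mathcal Q\le o(1).
\]
The left-hand side is at least $\mathcal Q-\mathcal P^2/1.836$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $s$ is small and $E$ is not a half-space. By Lemma \ref{lem:b}, $b\le1.07$. We exhibit an admissible triple for which
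\begin{equation}\label{eq:goal}
\mathcal Q-\mathcal P^2/1.836\ge0.01.
\end{equation}
This contradicts Proposition \ref{prop:lower} once $s$ is below an absolute constant.

\medskip\noindent\textbf{Case 1:} $b\le0.65$. Take
\[
\lambda=0.9b,\qquad A_1=0.26,\qquad A_2=2.57-0.68b^2.
\]
This triple is admissible, and $0<\mathcal P\le1.908-0.511b^2$. By \eqref{eq:m}, $m\le N$ and $m^2\le0.86N$. Hence
\[
\mathcal Q\ge2.57-1.1545b^2-0.175b^4+(0.821-0.181b^2)N-(1.229-0.272b^2)Y.
\]
We insert $Y\le\frac23N+0.4245$ from \eqref{eq:Y}. The resulting coefficient of $N$ is positive, so $\mathcal Q\ge2.048-1.04b^2-0.175b^4$. Therefore
\[
\mathcal Q-\mathcal P^2/1.836\ge0.065+0.022b^2-0.318b^4\ge0.017.
\]

\medskip\noindent\textbf{Case 2:} $0.65\le b\le1.07$. We distinguish three ranges. In each we choose an admissible triple and a linear lower bound for $N$:
\[
\begin{array}{c|l|ccc|l}
&\text{range}&\lambda&A_1&A_2&\text{bound}\\\hline
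\text{(a)}&0.65\le b\le0.8&0.67&0.28&2.54&N\ge Y-0.192\\
\text{(b)}&0.8\le b\le1.07,\ Y\ge\frac12&0.8&0.36&1.9&N\ge0.44Y+0.279\\
\text{(c)}&0.8\le b\le1.07,\ Y\le\frac12&0.8&0.32&3.2&N\ge Y
\end{array}
\]
These bounds follow from \eqref{eq:Y}. In (a), use $N\ge\frac\pi4Y$ for $Y\le0.89$, and $N\ge\frac32Y-\frac2\pi$ otherwise. In (b), use $N\ge\sqrt{Y/2}$ and concavity for $Y\le0.81$, and $N\ge\frac\pi4Y$ otherwise. In (c), use $N\ge\sqrt{Y/2}$.

After the bound for $N$ is inserted in $\mathcal Q$, the coefficient of $Y$ is nonnegative in each range, and we drop this term. We also use $m\le L:=1.241-0.75b$. With $\Lambda=0.673L^2+0.356L$, we get $\mathcal Q\ge\mathcal Q_0(b)$, where
\[
\mathcal Q_0(b)=\begin{cases}
2.321+0.5963b-1.4388b^2-0.4489\Lambda&\text{in (a)},\\
2.256+0.712b-1.28b^2-0.64\Lambda&\text{in (b)},\\
3.2+0.712b-1.645b^2-0.64\Lambda&\text{in (c)}.
\end{cases}
\]
Since $\mathcal P$ is affine in $b$, the function $\mathcal Q_0-\mathcal P^2/1.836$ is concave. It is enough to evaluate it at the endpoints, where $\mathcal P>0$ and
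\[
\begin{array}{c|cc|cc|cc}
&\multicolumn{2}{c|}{\text{(a)}}&\multicolumn{2}{c|}{\text{(b)}}&\multicolumn{2}{c}{\text{(c)}}\\
b&0.65&0.8&0.8&1.07&0.8&1.07\\\hline
\mathcal P\le&1.811&1.727&1.747&1.566&1.997&1.816\\
\mathcal Q_0\ge&1.808&1.650&1.683&1.369&2.393&1.895\\
\mathcal Q_0-\mathcal P^2/1.836\ge&0.021&0.025&0.020&0.033&0.220&0.098
\end{array}
\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A minimizer is smooth near every point where a blow-up is a half-space \cite{CRS,BFV}. Minimizing cones in $\R^2$ are flat \cite{SV}. By the dimension reduction of \cite[Section 10]{CRS}, a nonflat minimizing cone of least dimension is regular. It is also stable, so Theorem \ref{thm:main} shows that this dimension is at least $6$. The same reduction then gives (i).

If there are no singular minimizing cones in dimensions up to $n$, then entire $s$-minimal graphs over $\R^n$ are affine \cite{FV}. This gives (ii).

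The main theorem of \cite{CCS2} states that stable solutions in $\R^n$ are one-dimensional, provided regular stable $s$-minimal cones are flat in all dimensions from $3$ to $n$. Monotone solutions are stable, so (iii) follows.
\end{proof}

\section{Proof of Lemma \ref{lem:b}}\label{sec:b}

We may assume $b>0$. We first show that $\nu_e^-\not\equiv0$, by a maximum principle argument as in \cite{FaV}. By \eqref{eq:jacobi}, a nonnegative function $v\cdot\nu$, with $v\in\R^5$, that vanishes at a point of $\Gamma$ vanishes identically. So if $\nu_e\ge0$, then $\nu_e>0$. The set $\nu(\Gamma)$ is compact, hence for each $v$ the quotient $v\cdot\nu/\nu_e$ attains its minimum $t$. Then $(v-te)\cdot\nu\equiv0$. Thus $\nu$ is constant and $E$ is a half-space, which is excluded.

Define the continuous kernel
\[
\kappa=\begin{cases}
\frac3{8z}&\text{if }\frac58\le c<1,\\
1&\text{if }\frac27\le c\le\frac58,\\
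\frac23+c+\frac7{12}c^2&\text{if }-1\le c\le\frac27.
\end{cases}
\]
We have $T_0\le\frac3{8z}\le\kappa\le K_0$. This is clear for $c\ge\frac27$. For $c\le\frac27$, the cubic $z\kappa$ exceeds $0.42$, and $K_0-\frac23-c=\frac{c^2(4-3c)}{3z^2}\ge\frac7{12}c^2$.

By \eqref{eq:Kconv}, the kernel $\kappa_s=T_s+\vartheta_s(\kappa-T_0)$ lies between $T_s$ and $K_s$. Therefore \eqref{eq:test2} gives
\[
\int\nu_e^-\;e\cdot\Psi[\kappa_s]=\iint\kappa_s\,\nu_e^-\big((\nu_e')^+-(\nu_e')^-\big)\le0.
\]
So $e\cdot\Psi[\kappa_s](x)\le0$ at some $x\in\Gamma$. Put $G=\kappa-1$ and $t=1-(e\cdot x)^2$. Since $\Psi[1]=be$, formulas \eqref{eq:Tconv} and \eqref{eq:Psi} and Lemma \ref{lem:means} give
\[
b\le|e\cdot\Psi[G](x)|+o(1)\le\int_0^\pi\sqrt{t\alpha_G^2+(1-t)\beta_G^2}\;d\theta+o(1).
\]
The integrand vanishes for $\frac27<c<\frac58$. Let $I_1$ and $I_2$ be the integrals over $\{c\ge\frac58\}$ and $\{c\le\frac27\}$.

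For $\theta\le\theta_0:=\arccos\frac58$,
\[
\alpha_G=\tfrac1\pi(2-z)^2\big(\tfrac38+\tfrac98z-4z^2\big),\qquad\beta_G=\tfrac34\big(\tfrac32-11z+\tfrac{105}8z^2-4z^3\big)\sin\theta.
\]
Integrating these trigonometric polynomials, we find $\theta_0\int_0^{\theta_0}\alpha_G^2\,d\theta<0.171$ and $\theta_0\int_0^{\theta_0}\beta_G^2\,d\theta<0.046$. By the Cauchy--Schwarz inequality,
\[
I_1^2\le0.171\,t+0.046\,(1-t).
\]

For $c\le\frac27$,
\[
\alpha_G=-\tfrac1\pi\big(\tfrac43-5c-\tfrac72c^2\big)\sin^4\theta,\qquad\beta_G=-\tfrac34\big(1+\tfrac52c-5c^2-\tfrac72c^3\big)\sin^3\theta.
\]
Here we use the Cauchy--Schwarz inequality with weight $\sin^3\theta$, together with
\begin{gather*}
\int_{-1}^{2/7}(1-c^2)\,dc<0.9447,\qquad\int_{-1}^{2/7}\big(\tfrac43-5c-\tfrac72c^2\big)^2(1-c^2)^2\,dc<3.365,\\
\int_{-1}^{2/7}\big(1+\tfrac52c-5c^2-\tfrac72c^3\big)^2(1-c^2)\,dc<1.346.
\end{gather*}
This yields $I_2^2\le0.323\,t+0.716\,(1-t)$. Consequently
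\[
(I_1+I_2)^2\le4I_1^2+\tfrac43I_2^2\le1.139<1.068^2,
\]
and $b\le1.068+o(1)$. \qed

\section{Proof of Lemma \ref{lem:short}}\label{sec:short}

Let $w=\Pi^2/(3z^2)$ for $c\ge0$ and $w=0$ for $c<0$. On $\Gamma$ define
\[
f=x\cdot S\nu,\qquad\sigma=\nu\cdot S\nu,\qquad h=1+\sqrt{1-f^2}.
\]
Then $\int f=2N$. Since $|S\nu|=1$ and $x\perp\nu$, we have $1+|\sigma|\le h\le2$.

\medskip\noindent\textbf{Step 1: a nonlocal Stokes identity.} Fix $x\in\Gamma$ and put $v=S\nu-fx$. Both $\nu$ and $v$ are orthogonal to $x$. So the field $y\mapsto(\nu\cdot y)v-(v\cdot y)\nu$ generates rotations that fix $x$, and it stays divergence free when multiplied by a function of $c$. For $w_R=\min\{w,R\}$ we obtain
\[
\int w_R\Big((y\cdot\nu)(\nu\cdot S\nu')-f\,(y\cdot\nu)(x\cdot\nu')-(\nu\cdot\nu')(y\cdot S\nu-cf)\Big)d\mu(y)=0.
\]
Integrate in $x$ and add the same identity with $x$ and $y$ exchanged. With $D=\nu-\nu'$, we have
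\[
D\cdot(x-y)=-y\cdot\nu-x\cdot\nu',\qquad SD\cdot(x-y)=f+f'-y\cdot S\nu-x\cdot S\nu'.
\]
Letting $R\to\infty$, we arrive at
\begin{equation}\label{eq:stokes}
2\int fH=\iint w\,\big((\nu\cdot\nu')SD-(\nu\cdot S\nu')D\big)\cdot(x-y),
\end{equation}
where
\[
H(x)=\int w\,\big(z\,\nu\cdot\nu'+(y\cdot\nu)(x\cdot\nu')\big)\,d\mu(y).
\]
The limit is justified because the integrands are bounded by $Cw(z+|D|^2)$, which is integrable.

\medskip\noindent\textbf{Step 2: the right-hand side.} Since $\nu\cdot S\nu'=\frac12(\sigma+\sigma')-\frac12D\cdot SD$,
\[
(\nu\cdot\nu')SD-(\nu\cdot S\nu')D=\big((\nu\cdot\nu')\mathrm{Id}+\tfrac12D\otimes D\big)SD-\tfrac12(\sigma+\sigma')D.
\]
The matrix in parentheses has eigenvalues $\nu\cdot\nu'$ and $1$. So this vector has length at most $\frac12(h+h')|D|$. Let $\ep=\frac5{16}$. By symmetry and the inequality $\ep h|D||x-y|\le(1-\nu\cdot\nu')+\ep^2h^2z$,
\[
2\ep\int fH\le\iint w(1+4\ep^2z)(1-\nu\cdot\nu')+\ep^2\int h^2\,\nu\cdot\Psi[wz].
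\]
The kernel $wz$ is nondecreasing and supported in $\{c\ge0\}$, so $\alpha_{wz}\ge0$. By \eqref{eq:flat},
\[
\nu\cdot\Psi[wz]\le W:=\frac1\pi\int_0^{\pi/2}\Pi^2(1+c)\,d\theta=\frac{79}{400}+\frac{232}{375\pi}=0.3944\ldots
\]
Let $\mathcal E$ be the left-hand side in Lemma \ref{lem:short}. As $\frac43\ep^2=\frac{25}{192}$, we have shown that
\begin{equation}\label{eq:E}
\mathcal E\ge\frac58\int fH-\frac{25}{256}W\int h^2.
\end{equation}

\medskip\noindent\textbf{Step 3: the function $H$.} The number $H(x)$ is the flux through $\Gamma$ of the tangent field
\[
y\mapsto w\,\big(z\nu+(y\cdot\nu)(x-y)\big).
\]
This field is $O(\theta^{-2})$ near $x$, and its divergence is $(z\dot w-4w)\,y\cdot\nu$. Hence
\[
H=\int_0^{\pi/2}\gamma\;\nu\cdot\Phi_\theta\,d\theta,\qquad\gamma=\frac8{3\pi}\xi^2\,\Pi\,\Theta,\qquad\Theta=1.8c^2-0.4c-0.4.
\]
Applying this to an equator shows that $\int_0^{\pi/2}\gamma\,d\theta=W$. We claim that
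\begin{equation}\label{eq:gamma}
\int_0^{\pi/2}\gamma^-\,d\theta\le0.05,\qquad\frac58\gamma^+\le\frac2\pi Q\quad\text{on }\Big[0,\frac\pi2\Big].
\end{equation}

Where $\gamma<0$ we have $0\le c\le0.6$ and $|\Theta|\le1.8(0.6-c)(c+0.4)$. Using $c(0.6-c)\le0.09$, we get $\Pi|\Theta|\le0.124$ and $\gamma^-\le0.068$. This range has length less than $0.65$ in $\theta$, which proves the first bound.

Where $\gamma>0$ we have $z\le0.41$. There $\Pi=(1-z)(1-0.6z)$ and $\Theta=1-3.2z+1.8z^2$ are products of positive factors of the form $1-az$, so $\Pi\Theta\le\exp(-4.8z)$. The function $\log(\xi^{16}(1+9z))$ is concave in $z$. Comparing values at $0$ and $0.41$ shows that it is at least $-5.2z$. Thus $\xi^2\Pi\Theta\le\exp(0.164)\,Q\le1.2\,Q$, which proves the second bound.

Since $|f|\le1$ and $0\le\delta_\theta\le2$, it follows from \eqref{eq:gamma} that
\[
\frac58\int fH=\frac58\int f\Big(W-\int_0^{\pi/2}\gamma\,\delta_\theta\,d\theta\Big)\ge W\int\Big(\frac58f-0.16f^-\Big)-\frac32\mathcal D.
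\]

\medskip\noindent\textbf{Step 4: conclusion.} For $-1\le f\le1$,
\[
\frac58f-0.16f^--\frac{25}{256}\big(1+\sqrt{1-f^2}\big)^2\ge\frac{25}{24}f-\frac7{12}.
\]
Indeed, on $[0,1]$ the left-hand side is convex and the right-hand side is its tangent at $f=\frac45$. On $[-1,0]$ the left-hand side is at least $0.785f-\frac{25}{64}$. Together with \eqref{eq:E}, this gives
\[
\mathcal E\ge W\Big(\frac{25}{12}N-\frac7{12}p\Big)-\frac32\mathcal D\ge0.821N-0.231p-\frac32\mathcal D .
\]
The lemma is proved. \qed

\end{document}
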